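# Spectral analysis of the kinetic Langevin process and the Helffer–Nier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helffer and Nier conjectured that the generator of the kinetic Langevin process has compact resolvent exactly when the Witten Laplacian with the same potential $U$ does. We show that the conjecture fails, even for the polynomial $U=x_1^2x_2^2-x_1^3x_2^3$ and for a bounded analytic perturbation of a Gaussian potential on $\mathbb R$. We then prove it, in every dimension, for all polynomials that are bounded below or have $e^{-U}$ integrable. In this case the essential spectra of both operators lie at distance exactly $\ell^2/4$ from the imaginary axis, where $\ell=\liminf_{|x|\to\infty}U(x)/|x|$. If $e^{-U}$ is integrable, exponential convergence in $L^2$ is equivalent to $\ell>0$. We also prove the conjecture for all smooth potentials whose Hessian is bounded below.

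*MSC2020:* 35P05, 35Q84, 47A10, 60J60.

*Keywords:* Kramers–Fokker–Planck operator, Witten Laplacian, compact resolvent, essential spectrum, hypocoercivity, Lipschitz selection.

## 1. Introduction

The kinetic Langevin process is a basic model of statistical physics and a standard tool in simulation. For a smooth *potential function* $U:\mathbb R^d\to\mathbb R$ it solves
$$dX=V\,dt,\qquad dV=-\nabla U(X)\,dt-V\,dt+\sqrt2\,dB .$$
Up to sign and unitary equivalence, its generator $L$ is the Kramers–Fokker–Planck operator. The overdamped process has generator $-W$, where $W$ is the Witten Laplacian. Since $W$ is selfadjoint and elliptic while $L$ is neither, one would like to deduce spectral properties of $L$ from those of $W$.

Helffer and Nier showed that $W$ has compact resolvent whenever $L$ does, and conjectured the converse [11, Conjecture 1.2]. The conjecture has been verified when the higher derivatives of $U$ are suitably dominated by the gradient [11, 12, 14, 15], for polynomials of degree at most two [2], and for a class of polynomials defined by a condition on the Hessian eigenvalues [1]. These conditions exclude potentials with narrow valleys running off to infinity. We know of no earlier counterexample, and of no proof that covers all confining polynomials. This paper provides both.

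An analogue of the conjectured implication appears in the analysis of the one-dimensional zigzag process by Bierkens and Verduyn Lunel [3]. Under conditions on $U''$, they obtain a compact resolvent by using the part of a function that is odd in the velocity to bound the force term by the graph norm. They identify the adjoint of the generator as its conjugate by the velocity flip, bound the resolvent on vertical lines, and apply Gearhart's theorem. They also detect a failure of compactness on functions that are merely transported.

As in [3], we use the velocity flip, resolvent bounds on vertical lines and Gearhart's theorem. The force is controlled through a weight that is odd in the velocity and is built from a slowly varying vector field $Y$ with $Y\cdot\nabla U$ large. Terms of the form $v\cdot Y(x)$ are familiar from Lyapunov functions [16, 19] and multiplier arguments [15]. In particular, Wu [19] assumes the existence of a field of this kind. The main new point is that such a field exists for every polynomial of at least linear growth, however its valleys bend or narrow. We construct it from the finiteness principle for Lipschitz selections of Fefferman and Shvartsman [9].

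The paper is organized as follows. Section 2 fixes notation and assumptions. Section 3 contains the force estimate and a criterion for compactness (Theorem 3.4). Section 4 treats the spectrum near the imaginary axis and convergence to equilibrium. Section 5 proves the conjecture when the Hessian is bounded below (Theorem 5.1). The main result, for polynomial and more generally semialgebraic potentials, is Theorem 6.4 in Section 6. The counterexamples are in Section 7 (Theorem 7.2), and Section 8 compares the results with earlier criteria. Two standard lemmas are collected in the appendix.

## 2. Notation and assumptions

Throughout, $U\in C^\infty(\mathbb R^d)$ is real valued and $E=\mathbb R^d\times\mathbb R^d$. Put $\nu(dx)=e^{-U(x)}dx$, and let $\mu$ be the product of $\nu$ and the standard Gaussian measure. These measures need not be finite.

### 2.1. Notation

We write $\|\cdot\|$ for the norms of the complex spaces $L^2(\mu)$ and $L^2(\nu)$. Let
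$$A=v\cdot\nabla_x-\nabla U\cdot\nabla_v,\qquad Fu(x,v)=u(x,-v).$$
The operator $L$ is the closure in $L^2(\mu)$ of $A+\Delta_v-v\cdot\nabla_v$, defined on $C_c^\infty(E)$. The operator $W=-\Delta+\nabla U\cdot\nabla$ is the selfadjoint operator in $L^2(\nu)$ associated with the form $\|\nabla f\|^2$ on $H^1(\nu)$. Multiplication by the square roots of the densities turns $W$ and $-FLF$ into the operators of [11],
$$-\Delta+\tfrac14|\nabla U|^2-\tfrac12\Delta U\qquad\text{and}\qquad A-\Delta_v+\tfrac14|v|^2-\tfrac d2 .$$

The essential spectrum $\sigma_{\rm ess}(T)$ is the set of $\gamma\in\mathbb C$ for which $\gamma-T$ is not Fredholm. With $\inf\emptyset=\infty$, define
$$s(W)=\inf\sigma_{\rm ess}(W),\qquad s(L)=\inf\{-\operatorname{Re}\gamma:\gamma\in\sigma_{\rm ess}(L)\}.$$
The resolvent of $W$ is compact if and only if $s(W)=\infty$. When $\nu$ is finite, $\Pi$ denotes the orthogonal projection of $L^2(\mu)$ onto the constants.

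### 2.2. Assumptions on the potential function

**Assumption A1** (Semiconvexity). There is $m\ge0$ such that $\nabla^2U\ge-mI$ on $\mathbb R^d$.

**Assumption A2** (Semialgebraicity). The graph of $U$ is a finite union of sets defined by finitely many polynomial equations and inequalities.

**Assumption A3** (Growth). $\ell:=\liminf_{|x|\to\infty}U(x)/|x|\in[0,\infty]$.

Every polynomial satisfies A2. Every potential that is bounded below satisfies A3.

**Lemma 2.1.** *Suppose A2 holds. There are $p,c,C>0$ such that $|\nabla U(x)|\le C(1+|x|)^p$ and*
$$\nu\big(B(y,|y|^{-p})\big)\ge c\,|y|^{-pd}e^{-U(y)},\qquad |y|\ge1. \tag{2.1}$$
*In particular, A3 holds if $\nu$ is finite.*

*Proof.* The function $|\nabla U|$ is continuous and semialgebraic, so it grows at most polynomially [4, Section 2.6]. Hence $U-U(y)$ is bounded on the ball in (2.1), uniformly in $y$, and (2.1) follows. If $\nu$ is finite, (2.1) gives $U(y)\ge-pd\log|y|-C'$. ∎

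The *restoring force at infinity* $b_\infty\in[0,\infty]$ is the supremum of all $b\geq0$ with the following property: for every $\lambda>0$ there is a $\lambda$-Lipschitz map $Y:\mathbb R^d\to\mathbb R^d$ such that
$$|Y|\le1\ \text{ on }\mathbb R^d,\qquad Y\cdot\nabla U\ge b\ \text{ outside a compact set}. \tag{2.2}$$

## 3. The Langevin semigroup in $L^2(\mu)$

### 3.1. The generator and its adjoint

**Proposition 3.1.** *The operator $L$ generates a strongly continuous contraction semigroup $(P(t))_{t\ge0}$, and $L^\star=FLF$. The domain $\mathcal D(L)$ consists of all $u\in L^2(\mu)$ for which the distribution $Lu$ lies in $L^2(\mu)$. For such $u$,*
$$\operatorname{Re}\langle Lu,u\rangle=-\|\nabla_vu\|^2. \tag{3.1}$$

*Proof.* For every smooth $U$ the operator $L$ is maximally dissipative [11, Section 5.2], so it generates a contraction semigroup.

On $C_c^\infty(E)$ the operator $A$ is antisymmetric and anticommutes with $F$, while $\Delta_v-v\cdot\nabla_v$ is symmetric and commutes with $F$. Hence $FLF\subset L^\star$. Both are generators, so they coincide. It follows that $C_c^\infty(E)$ is a core for $L^\star$, and $L=L^{\star\star}$ has the stated domain. Identity (3.1) holds on $C_c^\infty(E)$ by partial integration and extends by closure. ∎

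We recall the known half of the conjecture.

**Lemma 3.2** ([11]). *If $L$ has compact resolvent, so does $W$.*

*Proof.* A function $f\in H^1(\nu)$, viewed as a function on $E$, belongs to $\mathcal D(L)$, and $\|Lf\|=\|v\cdot\nabla f\|=\|\nabla f\|$. So compactness of the embedding $\mathcal D(L)\subset L^2(\mu)$ implies that of $H^1(\nu)\subset L^2(\nu)$. ∎

### 3.2. Compactness of the resolvent

The next estimate involves no second derivatives of $U$ and is uniform in $\operatorname{Im}\gamma$.

**Lemma 3.3** (Force estimate). *Let $b,\lambda,\theta>0$ and $M\ge1$ satisfy*
$$\eta:=\theta\,(bM^{-2}+\lambda)\le\tfrac18,$$
*and put $\rho=\theta b-\theta^2-4d\eta$. Suppose some $\lambda$-Lipschitz field $Y$ satisfies (2.2). Then there is $\zeta\in C_c^\infty(E)$ such that, for all $u\in\mathcal D(L)$ and $\operatorname{Re}\gamma>-\rho$,*
$$\|u\|\le\frac{e^{4\theta M}}{\rho+\operatorname{Re}\gamma}\,\|(\gamma-L)u\|+\frac{\|\zeta u\|}{(\rho+\operatorname{Re}\gamma)^{1/2}}. \tag{3.2}$$

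*Proof.* Choose a smooth function $T$ with $T(s)=s$ on $[-M,M]$, $0\le T'\le1$ and $|T|\le2M$. Let
$$\varphi(x,v)=-\theta\,T(v\cdot Y(x)).$$
This function is locally Lipschitz, with $|\varphi|\le2\theta M$ and $|\nabla_v\varphi|\le\theta$.

It suffices to consider $u\in C_c^\infty(E)$. Put $g=e^\varphi u$. Partial integration gives
$$\operatorname{Re}\langle Au,e^{2\varphi}u\rangle=-\int(A\varphi)|g|^2d\mu .$$
Also $\operatorname{Re}\big(\nabla_vu\cdot\nabla_v(e^{2\varphi}\bar u)\big)=|\nabla_vg|^2-|\nabla_v\varphi|^2|g|^2$. Therefore
$$\operatorname{Re}\langle e^\varphi(\gamma-L)u,g\rangle=\operatorname{Re}\gamma\,\|g\|^2+\|\nabla_vg\|^2+\int\big(A\varphi-|\nabla_v\varphi|^2\big)|g|^2d\mu. \tag{3.3}$$

Gaussian partial integration gives $\||v|g\|^2\le d\|g\|^2+2\||v|g\|\,\|\nabla_vg\|$, and hence $\||v|g\|^2\le2d\|g\|^2+4\|\nabla_vg\|^2$. Since $\eta\le1/8$,
$$\|\nabla_vg\|^2\ge2\eta\,\||v|g\|^2-4d\eta\,\|g\|^2. \tag{3.4}$$

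Almost everywhere we have
$$A\varphi=\theta\,T'(v\cdot Y)\,\big(Y\cdot\nabla U-v\cdot(DY)v\big).$$
Choose $r$ such that $Y\cdot\nabla U\ge b$ for $|x|\ge r$. Since $T'(v\cdot Y)=1$ for $|v|\le M$,
$$A\varphi\ge\theta b\,\mathbf 1_{\{|v|\le M\}}-\theta\lambda|v|^2\ge\theta b-\eta|v|^2,\qquad |x|\ge r.$$
For $|x|\le r$ we have $A\varphi\ge-C-\eta|v|^2$. So the function $A\varphi-|\nabla_v\varphi|^2+2\eta|v|^2$ is bounded below on $E$, and it is at least $\theta b-\theta^2$ outside a compact set $K\subset E$.

Write $a=\rho+\operatorname{Re}\gamma$. By (3.3) and (3.4),
$$a\|g\|^2\le\|e^\varphi(\gamma-L)u\|\,\|g\|+C^2\|\mathbf 1_Ku\|^2,$$
with $C$ independent of $u$ and $\gamma$. Thus
$$\|g\|\le a^{-1}\|e^\varphi(\gamma-L)u\|+Ca^{-1/2}\|\mathbf 1_Ku\|.$$
This gives (3.2) for any $\zeta\in C_c^\infty(E)$ with $\zeta\ge Ce^{2\theta M}\mathbf 1_K$. ∎

**Theorem 3.4** (Compactness). *If $b_\infty=\infty$, then $L$ has compact resolvent and $P(t)$ is compact for every $t>0$.*

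*Proof.* Apply Lemma 3.3 with $\theta=1/M$, $b=M^3/16$ and $\lambda=1/16$. Then $\eta\le1/8$, $e^{4\theta M}=e^4$ and $\rho\ge M^2/16-1-d/2$. Taking $M$ large, we find for each $\delta>0$ a function $\zeta_\delta\in C_c^\infty(E)$ such that
$$\|u\|\le\delta\|(\gamma-L)u\|+\|\zeta_\delta u\|,\qquad\operatorname{Re}\gamma\ge0. \tag{3.5}$$

By Lemma A.1, each map $u\mapsto\zeta_\delta u$ is compact from $\mathcal D(L)$ to $L^2(\mu)$. By (3.5) and a diagonal argument, every sequence bounded in the graph norm has a Cauchy subsequence in $L^2(\mu)$. So the resolvent is compact.

Lemma A.1 also allows us to absorb the last term of (3.5) when $\gamma=1+\mathrm i\beta$ and $|\beta|\to\infty$. This gives
$$\limsup_{|\beta|\to\infty}\|(1+\mathrm i\beta-L)^{-1}\|\le\delta\qquad\text{for every }\delta>0.$$
An exponentially stable semigroup on a Hilbert space whose resolvent tends to zero along the imaginary axis is norm continuous for $t>0$ [8, Theorem II.4.20]. This applies to $e^{-t}P(t)$. Norm continuity for $t>0$ and a compact resolvent together imply that $P(t)$ is compact for $t>0$ [8, Theorem II.4.29]. ∎

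## 4. Spectral theory of the Langevin generator

A finite restoring force still controls the spectrum near the imaginary axis.

**Theorem 4.1** (Spectrum in a half-plane). *We have $s(W)\ge b_\infty^2/4$ and $s(L)\ge b_\infty^2/4$.*

*If $0\le\alpha<b_\infty^2/4$, the spectrum of $L$ in $\{\operatorname{Re}\gamma\ge-\alpha\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. The resolvent is uniformly bounded on this half-plane outside a bounded set.*

*Proof.* We may assume $b_\infty>0$. Let $0<b<b_\infty$ and let $Y$ be a $\lambda$-Lipschitz field satisfying (2.2). If $f\in C_c^\infty(\mathbb R^d)$ is supported far enough from the origin, then
$$b\|f\|^2\le\int(Y\cdot\nabla U)|f|^2d\nu=\int\operatorname{div}(|f|^2Y)\,d\nu\le d\lambda\|f\|^2+2\|f\|\,\|\nabla f\|.$$
Letting $\lambda\downarrow0$ and $b\uparrow b_\infty$, we obtain $s(W)\ge b_\infty^2/4$ from Lemma A.2.

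Given $\alpha$, choose $b<b_\infty$ with $b^2/4>\alpha$, and put $\theta=b/2$. For $M$ large and $\lambda$ small, Lemma 3.3 applies with $\rho>\alpha$. Hence
$$\|u\|\le C\big(\|(\gamma-L)u\|+\|\zeta u\|\big),\qquad\operatorname{Re}\gamma\ge-\alpha. \tag{4.1}$$
The map $u\mapsto\zeta u$ is compact on $\mathcal D(L)$, so $\gamma-L$ has closed range and finite-dimensional kernel. By the flip symmetry,
$$(\gamma-L)^\star=F(\bar\gamma-L)F, \tag{4.2}$$
so the cokernel is finite-dimensional too. Thus $\gamma-L$ is Fredholm whenever $\operatorname{Re}\gamma>-b_\infty^2/4$. This half-plane meets the resolvent set. The spectrum in it therefore consists of isolated eigenvalues of finite algebraic multiplicity [10, Theorem XVII.2.1].

If $-\alpha\le\operatorname{Re}\gamma\le1$ and $|\operatorname{Im}\gamma|$ is large, Lemma A.1 allows us to absorb the last term of (4.1). This gives $\|u\|\le C'\|(\gamma-L)u\|$. The same holds at $\bar\gamma$, so by (4.2) the operator $\gamma-L$ has an inverse of norm at most $C'$. For $\operatorname{Re}\gamma\ge1$ the resolvent has norm at most one. The remaining assertions follow. ∎

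**Theorem 4.2** (Spectral gap). *Suppose $\nu$ is finite and $b_\infty>0$. Then*
$$\kappa:=\inf\{-\operatorname{Re}\gamma:\gamma\in\sigma(L),\ \gamma\ne0\}>0.$$
*For every $0\le\alpha<\min(\kappa,b_\infty^2/4)$ there is $C$ such that $\|P(t)-\Pi\|\le Ce^{-\alpha t}$ for all $t\ge0$.*

*Proof.* By Proposition 3.1, $L1=L^\star1=0$. Hence $L=0\oplus L_0$, where $L_0$ is the part of $L$ in $\ker\Pi$.

Suppose $Lu=\mathrm i\beta u$ with $\beta$ real and $u\neq0$. By (3.1), $u$ does not depend on $v$, so $v\cdot\nabla_xu=\mathrm i\beta u$. Comparing coefficients of $v$ shows that $u$ is constant and $\beta=0$.

Together with Theorem 4.1, this gives $\kappa>0$ and shows that the resolvent of $L_0$ exists and is uniformly bounded on $\{\operatorname{Re}\gamma\ge-\alpha\}$. On a Hilbert space such a bound implies the stated decay, by the Gearhart–Prüss theorem [8, Theorem V.1.11]. ∎

## 5. The semiconvex case

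**Theorem 5.1.** *Suppose A1 holds. The following are equivalent:*

1. *$L$ has compact resolvent;*
2. *$W$ has compact resolvent;*
3. *$|\nabla U(x)|\to\infty$ as $|x|\to\infty$.*

*In this case $P(t)$ is compact for all $t>0$.*

*Proof.* Lemma 3.2 shows that 1 implies 2.

*2 implies 3.* Suppose $|\nabla U(a)|\le C$ for a sequence of points $a$ tending to infinity. For $x\in B(a,2)$, Assumption A1 gives
$$U(a)\le U(x)+2C+2m,\qquad U\big(\tfrac{x+a}2\big)\le\tfrac12\big(U(x)+U(a)\big)+\tfrac m2 .$$
Hence $U(\frac{x+a}2)\le U(x)+C+2m$. A change of variables gives $\nu(B(a,1))\ge c\,\nu(B(a,2))$, with $c>0$ independent of $a$.

Fix a cutoff function equal to one on $B(0,1)$ and supported in $B(0,2)$. Its translates to the points $a$ have bounded Rayleigh quotients. So $s(W)<\infty$ by Lemma A.2.

*3 implies 1.* The function $U_a=U+\frac m2|\cdot-a|^2$ is convex. Let $z_a$ minimize it over $\bar B(a,2)$, and put $R_a=\min_{\bar B(a,2)}|\nabla U_a|$. Then $R_a\to\infty$ as $|a|\to\infty$.

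Let $x\in B(a,1)$ and $R_a>0$. Following the steepest descent curve of $U_a$ from $x$ for unit length shows that $U_a(x)-U_a(z_a)\ge R_a$. By convexity,
$$(x-z_a)\cdot\nabla U(x)\ge(x-z_a)\cdot\nabla U_a(x)-3m\ge R_a-3m .$$

Let $(\psi_a)_{a\in d^{-1/2}\mathbb Z^d}$ be a partition of unity formed by translates of one nonnegative smooth function, with $\psi_a$ supported in $B(a,1)$. The field
$$Y_0(x)=\sum_a\psi_a(x)(x-z_a)$$
is bounded and Lipschitz, and $Y_0\cdot\nabla U\to\infty$. Small multiples of $Y_0$ show that $b_\infty=\infty$, so Theorem 3.4 applies. ∎

## 6. The semialgebraic case

Near a narrow valley the direction of $\nabla U$ changes very rapidly, so we cannot take $Y=\nabla U/|\nabla U|$. We first choose $Y$ at finitely many points, using tangents of curves that go to infinity, and then pass to a global field.

### 6.1. Construction of the vector field

**Theorem 6.1** (Fefferman and Shvartsman [9, Theorem 1.1]). *There are $N\in\mathbb N$ and $\Gamma>0$, depending only on $d$, with the following property. Let $\mathcal M$ be a metric space, and for each $x\in\mathcal M$ let $K(x)\subset\mathbb R^d$ be nonempty, compact and convex. Suppose that on every subset of $\mathcal M$ with at most $N$ points there is a $\lambda$-Lipschitz map $\xi$ with $\xi(x)\in K(x)$. Then there is a $\Gamma\lambda$-Lipschitz map $Y$ on $\mathcal M$ with $Y(x)\in K(x)$ for all $x$.*

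We also use three standard facts from semialgebraic geometry [4, 7].

- **(S1)** Sets defined from semialgebraic sets by first-order formulas are semialgebraic (Tarski–Seidenberg).
- **(S2)** A semialgebraic family of nonempty sets admits a semialgebraic choice function.
- **(S3)** For large $t$, a semialgebraic function $f(t)$ is a convergent Puiseux series in $1/t$. So either $f$ vanishes for large $t$, or $f(t)\sim ct^a$ with $c\ne0$ and $tf'(t)/f(t)\to a$.

**Proposition 6.2** (Restoring field). *Suppose A2 holds and $\ell>0$. Let $0<b<\ell$, $B>0$ and $\lambda>0$. There are $r>0$ and a $\lambda$-Lipschitz map $Y:\mathbb R^d\to\bar B(0,1)$ such that, for $|x|\ge r$,*

- *(i) $Y(x)\cdot\nabla U(x)\ge b$;*
- *(ii) $\big|Y(x)-x/|x|\big|\le\lambda$;*
- *(iii) $Y(x)\cdot\nabla U(x)\le B+\lambda$ if $U(x)\le B|x|$.*

*In particular $b_\infty\ge\ell$.*

*Proof.* For $x\ne0$, let $K(x)$ be the set of vectors in $\bar B(0,1)$ that satisfy (i)–(iii) at $x$. It is compact and convex. Call a tuple $(x_1,\dots,x_N)$ of nonzero points *good* if there are $\xi_k\in K(x_k)$ with
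$$|\xi_k-\xi_l|\le\Gamma^{-1}\lambda\,|x_k-x_l|\qquad\text{for all }k,l.$$
By (S1), the good tuples form a semialgebraic set.

*Claim: there is $r>0$ such that every tuple with $\min_k|x_k|\ge r$ is good.*

*Proof of claim.* Otherwise (S2) provides semialgebraic curves $x_1(t),\dots,x_N(t)$ with $|x_k(t)|\ge t$ such that the tuple is good for no $t>0$. By (S3),
$$x_k(t)=t^{a_k}(c_k+o(1)),\qquad x_k'(t)=t^{a_k-1}(a_kc_k+o(1)),$$
with $a_k>0$ and $c_k\in\mathbb R^d\setminus\{0\}$. We show that, for large $t$, the unit tangents $\xi_k=x_k'/|x_k'|$ make the tuple good.

Both $\xi_k$ and $x_k/|x_k|$ converge to $c_k/|c_k|$, so (ii) holds for large $t$.

The function $U(x_k(t))$ is semialgebraic. Since $\ell>0$, it is asymptotic to a positive multiple of $t^{a_k'}$ with $a_k'\ge a_k$. Hence
$$\xi_k\cdot\nabla U(x_k)=\frac{\frac{d}{dt}U(x_k)}{|x_k'|}=\Big(\frac{a_k'}{a_k}+o(1)\Big)\frac{U(x_k)}{|x_k|}.$$
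This gives (i) for large $t$. If $U(x_k)\le B|x_k|$ for arbitrarily large $t$, then $a_k'=a_k$, and (iii) follows as well.

Finally, (S3) applied to each component of $x_k-x_l$ gives $|x_k'-x_l'|\le C|x_k-x_l|/t$ for large $t$. Therefore
$$|\xi_k-\xi_l|\le\frac{2|x_k'-x_l'|}{|x_k'|}\le\frac{2C}{t|x_k'|}\,|x_k-x_l| .$$
Since $t|x_k'|\to\infty$, the tuple is good for large $t$. This contradiction proves the claim.

Repeated points are allowed in a tuple. So the claim shows that $K(x)\neq\emptyset$ for $|x|\ge r$, and that the hypothesis of Theorem 6.1 holds on $\mathcal M=\{|x|\ge r\}$ with constant $\lambda/\Gamma$. We obtain a $\lambda$-Lipschitz selection on $\mathcal M$. Extend it to $\mathbb R^d$ by Kirszbraun's theorem and compose with the projection onto $\bar B(0,1)$. ∎

### 6.2. Approximate eigenfunctions

We next show that the bound of Theorem 4.1 is attained. The radial factor used below is a test function of Brooks [5].

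**Lemma 6.3.** *Suppose A2 and A3 hold with $\ell<\infty$. Then $s(W)\le\ell^2/4$ and $-\ell^2/4\in\sigma_{\rm ess}(L)$.*

*Proof.* Put $\theta=\ell/2$ and fix a small $\varepsilon>0$. If $\ell>0$, take $Y$ from Proposition 6.2 with $b=\ell-\varepsilon$, $B=\ell+\varepsilon$ and $\lambda=\varepsilon$. If $\ell=0$, take $Y=0$.

Choose points $y_n$ with $R_n=|y_n|\to\infty$ and $U(y_n)/R_n\to\ell$. Define
$$f_n(x)=\exp\big(\theta|x|-\varepsilon\big||x|-R_n\big|\big),\qquad u_n(x,v)=f_n(x)\,e^{\theta v\cdot Y(x)},$$
and let
$$G_n=\{x:|x|\ge R_n/2,\ U(x)\le(\ell+\varepsilon)|x|\}.$$

Since $U(x)\ge(\ell-\varepsilon/2)|x|-C_\varepsilon$, each function $f_n^2e^{-U}$ decays exponentially. On $\{|x|\le R_n/2\}$ it is at most a constant times $e^{-\varepsilon R_n/2}$. On $\{U>(\ell+\varepsilon)|x|\}$ it is at most $e^{-\varepsilon|x|}$. On the other hand, (2.1) at $y_n$ gives $\|f_n\|^2\ge e^{-o(R_n)}$. As $\nabla U$ grows at most polynomially,
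$$\int_{G_n^c}(1+|\nabla U|^2)f_n^2\,d\nu=o(\|f_n\|^2). \tag{6.1}$$

Gaussian integration gives $\|f_n\|\le\|u_n\|\le e^{\theta^2}\|f_n\|$, and the same bounds hold over any subset of positions. By (6.1), both $f_n/\|f_n\|$ and $u_n/\|u_n\|$ tend weakly to zero. Since $|\nabla f_n|\le(\theta+\varepsilon)f_n$, Lemma A.2 gives $s(W)\le(\theta+\varepsilon)^2$. This proves the first assertion.

Direct computation gives $Lu_n=Q_nu_n$ in the sense of distributions, where
$$Q_n=(\theta\pm\varepsilon)\,v\cdot\frac x{|x|}-\theta\,v\cdot Y+\theta\,v\cdot(DY)v-\theta\,Y\cdot\nabla U+\theta^2|Y|^2$$
and the sign is that of $R_n-|x|$. We have $|Q_n|\le C(1+|v|^2)(1+|\nabla U|)$, so $u_n\in\mathcal D(L)$ by Proposition 3.1.

Note that $\theta^2-\theta\ell=-\ell^2/4$. For large $n$, properties (i)–(iii) therefore give
$$|Q_n+\ell^2/4|\le C\varepsilon(1+|v|^2),\qquad x\in G_n,$$
with $C$ depending only on $\ell$. For $\ell=0$ this bound is immediate. Integrating in $v$ and using (6.1), we obtain
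$$\limsup_{n\to\infty}\frac{\|(L+\ell^2/4)u_n\|}{\|u_n\|}\le C(\ell,d)\,\varepsilon .$$

For a Fredholm operator $T$ there is $c>0$ such that $\liminf\|Tw_n\|\ge c$ for every normalized weakly null sequence in its domain. Since $\varepsilon$ is arbitrary, $L+\ell^2/4$ is not Fredholm. ∎

### 6.3. The main result

**Theorem 6.4** (The Helffer–Nier conjecture for confining polynomials). *Suppose A2 and A3 hold. For example, $U$ may be any polynomial that is bounded below or has $e^{-U}\in L^1(\mathbb R^d)$. Then*
$$s(L)=s(W)=\ell^2/4 .$$
*Moreover:*

1. *$L$ has compact resolvent if and only if $W$ has compact resolvent, if and only if $U(x)/|x|\to\infty$. In this case $P(t)$ is compact for every $t>0$.*
2. *Suppose $\nu$ is finite. Then $\|P(t)-\Pi\|$ decays exponentially if and only if $\nu$ satisfies a Poincaré inequality, if and only if $\ell>0$.*

*Proof.* We have $b_\infty\ge\ell$, by Proposition 6.2 if $\ell>0$ and trivially if $\ell=0$. Theorem 4.1 gives $s(L),s(W)\ge\ell^2/4$. Lemma 6.3 gives the reverse inequalities.

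If $\ell<\infty$, both operators have nonempty essential spectrum, so neither resolvent is compact. If $\ell=\infty$, Theorem 3.4 and Lemma 3.2 apply. This proves 1.

Let $\nu$ be finite. The kernel of $W$ consists of the constants, so the Poincaré inequality is equivalent to $s(W)>0$, that is, to $\ell>0$. If $\ell>0$, Theorem 4.2 gives exponential decay. Conversely, exponential decay makes $L$ invertible on $\ker\Pi$, so that $L$ is Fredholm. By Lemma 6.3 this excludes $\ell=0$. ∎

## 7. Examples

### 7.1. Counterexamples to the conjecture

The transport operator $A$ annihilates functions of the energy. This yields test functions on which $L$ does not see how steep a well is.

**Lemma 7.1.** *Let $\Omega\subset\mathbb R^d$ be bounded and open, let $q\in C^\infty(\mathbb R^d)$ be real valued, and put $h=U+q$ and $H=\frac12|v|^2+h$. Suppose $\chi\in C^\infty(\mathbb R)$ vanishes on $[c,\infty)$ for some $c<\min_{\partial\Omega}h$. Then $u=\chi(H)\mathbf 1_\Omega$ belongs to $C_c^\infty(E)$, and*
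$$Lu=\big[(v\cdot\nabla q+d-|v|^2)\chi'(H)+|v|^2\chi''(H)\big]\mathbf 1_\Omega. \tag{7.1}$$

*Proof.* The function $u$ vanishes for $x$ near $\partial\Omega$ and for large $|v|$. Formula (7.1) follows from $AH=v\cdot\nabla q$ and $\nabla_vH=v$. ∎

Fix $\psi\in C_c^\infty((-1,1))$ with $0\le\psi\le1$ and $\psi(0)=1$. Define a sum of thin spikes by
$$S(x)=\sum_{k\ge1}k\,\psi\big((x-k)/w_k\big),\qquad w_k=2^{-k-2}e^{-k}.$$
Then $\int(e^S-1)\,dx\le1$.

**Theorem 7.2** (Failure of the conjecture). *For each of the following potentials, $W$ has compact resolvent and $L$ does not:*

- *(a) $U(x)=x_1^2x_2^2-x_1^3x_2^3$ on $\mathbb R^2$;*
- *(b) $U(x)=x^2+S(x)$ on $\mathbb R$;*
- *(c) $U(x)=x^2-\cos(x^3)$ on $\mathbb R$.*

*In case (b), moreover, $\|P(t)-\Pi\|=1$ for all $t\ge0$.*

*Proof.* For $W$ we show that $\Lambda(r)\to\infty$, in the notation of Lemma A.2. For $L$ we construct infinitely many nonzero functions with disjoint supports and $\|Lu\|\le C\|u\|$. Throughout, $\chi$ is smooth, equals one on $(-\infty,\frac12]$, and vanishes on $[1,\infty)$.

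*(a)* Write $U=w(x_1x_2)$ with $w(s)=s^2-s^3$. The Witten Laplacian of $w$ on $\mathbb R$ has discrete spectrum, because $\frac14w'^2-\frac12w''\to\infty$. Its kernel is trivial, because $e^{-w}$ is not integrable. Hence there is $c>0$ with
$$\int|g'|^2e^{-w}ds\ge c\int|g|^2e^{-w}ds,\qquad g\in C_c^\infty(\mathbb R).$$
Rescaling and applying this in each variable separately gives $\|\nabla f\|^2\ge c\int|x|^2|f|^2d\nu$. So $\Lambda(r)\ge cr^2$.

For $a=3,6,9,\dots$, take
$$\Omega_a=\{|x_1-a|<1,\ |x_1x_2|<\tfrac12\},\qquad q=(x_1-a)^2 .$$
Since $w(s)\ge s^2/2$ for $|s|\le\frac12$, we have $h\ge0$ on $\Omega_a$ and $h\ge\frac18$ on $\partial\Omega_a$. Lemma 7.1 applies to $u_a=\chi(10H)\mathbf 1_{\Omega_a}$ and gives $|Lu_a|\le C\mathbf 1_{\Omega_a}$, with $C$ independent of $a$.

In the coordinates $(x_1-a,\,x_1x_2,\,v)$, neither $u_a$ nor $\Omega_a$ depends on $a$. In these coordinates the density of $\nu$ on $\Omega_a$ lies between two fixed positive multiples of $1/a$. Hence $\|Lu_a\|\le C\|u_a\|$.

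*(b)* For $1\le r\le x$ we have $\int_r^xe^{y^2/2+S(y)}dy\le2e^{x^2/2}$. If $f\in C_c^\infty((r,\infty))$, the Cauchy–Schwarz inequality gives
$$|f(x)|^2\le2e^{x^2/2}\int_r^x|f'(y)|^2e^{-y^2/2-S(y)}dy .$$
Multiply by $e^{-U(x)}\le e^{-x^2}$, integrate, and use $\int_y^\infty e^{-x^2/2}dx\le e^{-y^2/2}/y$. This gives $\|f\|^2\le\frac2r\|f'\|^2$. The same argument works on $(-\infty,-r)$, so $\Lambda(r)\ge r/2$.

For $k\ge4$ take $\Omega_k=(k,k+1)$ and $q=-k^2$. Then $h\ge0$ on $\Omega_k$ and $h\ge k$ on its boundary. Let $u_k=\chi(H-k+2)\mathbf 1_{\Omega_k}$.

The density of $\mu$ is $(2\pi)^{-1/2}e^{-k^2-H}$. By (7.1), $Lu_k$ is supported where $H\ge k-\frac32$ and $v^2\le2k$, and $|Lu_k|\le Ck$. So
$$\|Lu_k\|^2\le Ck^{5/2}e^{-k^2-k}.$$
On $[k+\frac1{4k},k+\frac1{2k}]\times[-1,1]$ we have $S=0$ and $H\le\frac52$, so $u_k=1$ there. Hence $\|u_k\|^2\ge ce^{-k^2}/k$, and $\|Lu_k\|/\|u_k\|\to0$.

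After normalization the $u_k$ are orthonormal, so $\Pi u_k\to0$. Also $\|P(t)u_k-u_k\|\le t\|Lu_k\|\to0$. Therefore $\|P(t)-\Pi\|=1$.

*(c)* The density of $\nu$ is within a factor $e$ of $e^{-x^2}$. The computation in (b) with $S=0$ then gives $\Lambda(r)\ge e^{-2}r/2$.

Put $s=x^3-2\pi k$, and take $\Omega_k=\{|s|<\pi\}$ and $q=1-(2\pi k)^{2/3}$. As $k\to\infty$, we have $h=1-\cos s+o(1)$ uniformly on $\bar\Omega_k$. For large $k$, the function $u_k=\chi(H)\mathbf 1_{\Omega_k}$ satisfies $|Lu_k|\le C\mathbf 1_{\Omega_k}$ and equals one when $|s|,|v|\le\frac12$. The density of $\nu$ in the variable $s$ varies by a bounded factor on $\Omega_k$. Hence $\|Lu_k\|\le C\|u_k\|$. ∎

**Remark 7.3.** These examples extend to all higher dimensions by adding $|x'|^2$ in the extra variables $x'$. The operator $W$ becomes a tensor sum of two nonnegative operators with compact resolvent. The test functions for $L$ are taken constant in the extra positions and velocities.

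### 7.2. Curved valleys

**Example 7.4.** For $k\in\mathbb N$ let
$$U=x_1^4+(1+x_1^2)^k(x_2-x_1^2)^2 .$$
With $s=x_2-x_1^2$ we have $U\ge x_1^4+s^2$ and $|x|\le x_1^2+|x_1|+|s|$. So $\ell=\infty$, and by Theorem 6.4 both the resolvent of $L$ and the operators $P(t)$, $t>0$, are compact.

**Example 7.5** (Rosenbrock potential). Let
$$U=(1-x_1)^2+100(x_2-x_1^2)^2 .$$
The same bound on $|x|$ gives $\ell\ge1$, and the parabola $x_2=x_1^2$ shows that $\ell=1$. The Langevin semigroup therefore converges exponentially in $L^2(\mu)$, while $s(L)=\frac14$ and the resolvent is not compact.

## 8. Discussion

### 8.1. Comparison to earlier compactness criteria

The criteria of [11, 12, 14, 15] bound the Hessian, or its positive part, by a fixed power of $1+|\nabla U|$. The class treated in [1] also allows large positive eigenvalues when negative ones compensate for them.

In Example 7.4, on the parabola $x_2=x_1^2$, the gradient has size $4|x_1|^3$. The Hessian there is positive semidefinite and has an eigenvalue of size at least $2(1+x_1^2)^k$. For large $k$ no condition of either type holds. The cited works also prove global subelliptic estimates with explicit weights, which we have not attempted.

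### 8.2. Comparison to hypocoercivity

The standard results [6, 18] deduce exponential convergence from a Poincaré inequality together with conditions such as $|\nabla^2U|\le C(1+|\nabla U|)$. Theorem 7.2(b) shows that some additional condition is necessary, even for $d=1$ and even if $W$ has discrete spectrum. Theorem 6.4 shows that none is needed for polynomials.

For instance, in Example 7.5 the gradient stays bounded along the curve $x_2=x_1^2+(x_1-1)/(200x_1)$ as $x_1\to\infty$, whereas $\partial_1^2U\to\infty$. The Hessian in that example is not bounded below either.

### 8.3. Polynomials that are not confining

Theorem 7.2(a) shows that Assumption A3 cannot be dropped from Theorem 6.4. In that example a valley of fixed depth becomes arbitrarily narrow. The overdamped process leaves such a valley quickly, whereas the kinetic process must first gain a fixed amount of energy. We do not give a necessary and sufficient condition for $L$ to have compact resolvent when $U$ is a polynomial with $\ell<0$. By this example, any such condition must differ from the one for $W$.

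## Appendix A. Technical lemmas

### A.1. A local estimate on vertical lines

We use Hörmander's estimate [13] in the following form. Suppose that smooth real vector fields $Z_0,\dots,Z_d$ on $\mathbb R^n$, together with their iterated brackets, span $\mathbb R^n$ at every point. Then for each compact set $K$ there are $\epsilon,C>0$ such that
$$\|w\|_{H^\epsilon}\le C\Big(\big\|\big(Z_0+\textstyle\sum_{j\geq1}Z_j^2\big)w\big\|_{L^2}+\|w\|_{L^2}\Big)$$
for all smooth $w$ supported in $K$.

**Lemma A.1.** *For each $\zeta\in C_c^\infty(E)$ there are $\epsilon,C>0$ such that*
$$\|\zeta u\|_{H^\epsilon(\mathbb R^{2d})}+|\beta|^\epsilon\|\zeta u\|\le C\big(\|(\mathrm i\beta-L)u\|+\|u\|\big)$$
*for all $\beta\in\mathbb R$ and $u\in\mathcal D(L)$. In particular, $u\mapsto\zeta u$ is compact from $\mathcal D(L)$ to $L^2(\mu)$.*

*Proof.* On $\mathbb R\times E$ take $Z_j=\partial_{v_j}$ and $Z_0=-\partial_t+A-v\cdot\nabla_v$. Since $[Z_j,Z_0]=\partial_{x_j}-\partial_{v_j}$, the spanning condition holds.

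Fix a nonzero $\omega\in C_c^\infty(\mathbb R)$. For $u\in C_c^\infty(E)$ put $w=\omega(t)e^{\mathrm i\beta t}\zeta u$. Then
$$(L-\partial_t)w=e^{\mathrm i\beta t}\big[\omega\big(\zeta(L-\mathrm i\beta)u+uL\zeta+2\nabla_v\zeta\cdot\nabla_vu\big)-\omega'\zeta u\big].$$
By (3.1), $\|\nabla_vu\|^2\le\|(\mathrm i\beta-L)u\|\,\|u\|$. The density of $\mu$ is bounded above and below on $\operatorname{supp}\zeta$. Hörmander's estimate therefore gives
$$\|w\|_{H^\epsilon}\le C\big(\|(\mathrm i\beta-L)u\|+\|u\|\big).$$
The Fourier transform of $w$ is $\hat\omega(\tau-\beta)\,\widehat{\zeta u}$, so $\|w\|_{H^\epsilon}$ dominates both terms on the left of the asserted inequality, up to a constant. The inequality extends to $\mathcal D(L)$ by density. Compactness follows from Rellich's theorem. ∎

### A.2. The bottom of the essential spectrum of $W$

**Lemma A.2** (Persson's formula [17]). *Let*
$$\Lambda(r)=\inf\big\{\|\nabla f\|^2:\ f\in C_c^\infty(\{|x|>r\}),\ \|f\|=1\big\}.$$
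*Then*
$$s(W)=\inf\,\liminf_{n\to\infty}\|\nabla f_n\|^2=\lim_{r\to\infty}\Lambda(r),$$
*where the infimum is over sequences in $H^1(\nu)$ that are normalized and weakly null in $L^2(\nu)$.*

*Proof.* The first equality follows from the spectral theorem. Normalized functions whose supports go to infinity are weakly null, so $s(W)\le\lim\Lambda(r)$.

Conversely, let $(f_n)$ be normalized and weakly null, with $\|\nabla f_n\|$ bounded. By Rellich's theorem, $f_n\to0$ in $L^2_{\rm loc}$. Choose a smooth $\psi$ with $0\le\psi\le1$ that vanishes near $\bar B(0,r)$ and equals one outside a compact set. Then $\|\psi f_n\|\to1$ and $\|\nabla(\psi f_n)\|\le\|\nabla f_n\|+o(1)$. Each $\psi f_n$ can be approximated in $H^1(\nu)$ by functions in $C_c^\infty(\{|x|>r\})$. Hence $\liminf\|\nabla f_n\|^2\ge\Lambda(r)$. ∎
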